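\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ee}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Quantum symmetries of $\ee$-independence]{Quantum symmetries of $\ee$-independence and von Neumann equivalence of right-angled Artin groups}
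\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Atomless $\ee$-independent variables generate the von Neumann algebra of a right-angled Artin group. We assume that this group has finite outer automorphism group, which holds for almost all graphs $\ee$. We show that every finite index bimodule between two such factors is built from a quantum isomorphism of the graphs and from data attached to single vertices. In this sense the quantum group $S_n^\ee$ of Bichon and of Speicher and Weber is the quantum symmetry of $\ee$-independence. Moreover, two such groups are von Neumann equivalent if and only if their graphs are quantum isomorphic. It follows that von Neumann equivalence is undecidable and differs from measure equivalence. We also obtain finitely presented ICC groups with isomorphic group algebras and group factors which are not measure equivalent.
\end{abstract}

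\maketitle

\section{Introduction}

Let $\ee$ be the adjacency matrix of a simple graph on a set $V$ of $n$ vertices. The $\ee$-independence of M\l otkowski \cite{Mlo} and of Speicher and Wysocza\'nski \cite{SpW} is a rule for the mixed moments of variables $(x_v)_{v\in V}$. Under this rule, two variables are classically independent if their vertices are adjacent, and free otherwise. Speicher and Weber \cite{SW} set out to find the quantum groups belonging to this notion. Their candidate $S_n^\ee$ agrees with Bichon's quantum automorphism group of the graph \cite{Bic}, and they proved that it preserves the distribution of $\ee$-independent, identically distributed variables.

Are there further quantum symmetries? We study this question without distinguishing any generators. Consider the right-angled Artin group and its von Neumann algebra:
\[\FF_n^\ee:=\la a_v,\ v\in V\;|\; a_va_{v'}=a_{v'}a_v\textnormal{ if }\ee_{vv'}=1\ra,\qquad M_\ee:=L(\FF_n^\ee)\]
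Every $\ee$-independent family of selfadjoint variables with atomless distributions, for instance of semicirculars, generates a copy of $M_\ee$. The quantum symmetries of a II$_1$ factor, in the sense of subfactor theory, are its bimodules of finite index. We describe these bimodules, and more generally those between $M_\ee$ and $M_{\ee'}$.

Let $\ee'$ be a second graph, with vertex set $W$ and generators $b_w$. By a \emph{quantum isomorphism} from $\ee$ to $\ee'$ we mean a matrix $u=(u_{vw})$ of projections in a nonzero von Neumann algebra, whose rows and columns sum to $1$ and which satisfies:
\begin{equation}\label{EqRel}
u_{vw}u_{v'w'}=\begin{cases}u_{v'w'}u_{vw}&\textnormal{if }\ee_{vv'}=\ee'_{ww'}=1\\0&\textnormal{if }\ee_{vv'}\neq\ee'_{ww'}\end{cases}
\end{equation}
It is \emph{tracial} if the algebra has a faithful normal tracial state, and \emph{$d$-dimensional} if the algebra is $M_d(\CC)$. For $d=1$ this is an ordinary isomorphism. For $\ee=\ee'$, these are the relations $\mathring R^\ee$ of \cite{SW}, so $u$ is a representation of $C(S_n^\ee)$. Omitting the first line of \eqref{EqRel} yields the quantum isomorphisms of \cite{Ats}; we always require both lines.

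We write $\lk(v)$ for the set of neighbours of $v$ and put $\st(v):=\lk(v)\cup\{v\}$. We call $\ee$ \emph{rigid} if $n\geq2$ and:
\begin{itemize}
\item[(R1)] $\lk(v)\not\subset\st(v')$ for all $v\neq v'$,
\item[(R2)] $V\setminus\st(v)$ is connected for all $v$.
\end{itemize}
For $n\geq 2$, this holds if and only if $\FF_n^\ee$ has finite outer automorphism group \cite{Ser,Lau}. The proportion of rigid graphs tends to one as $n\to\infty$ \cite{ChF}.

Rigidity of these groups is well studied. Two groups coming from rigid graphs are isomorphic as soon as they are quasi-isometric, by Huang \cite{Hua}, or measure equivalent, by Horbez and Huang \cite{HH}. For graph products of von Neumann algebras \cite{CF}, the graph has been recovered from the algebra in various situations \cite{CDD,BCC,DV,HI}. Closest to us is the work of Horbez and Ioana \cite{HI}, who show for a large class of graphs that isomorphic factors $M_\ee$ have isomorphic graphs. We will see that this conclusion fails for bimodules of finite index, and that quantum isomorphism is its exact replacement.

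\section{Main results}

A bimodule between II$_1$ factors has \emph{finite index} if its left and right dimensions are finite. Two factors are \emph{virtually isomorphic} if they admit a nonzero bimodule of finite index.

\begin{theorem}[Sect. \ref{SectSym}]\label{MainBimod}
Let $\ee,\ee'$ be rigid and let $\cH\neq 0$ be an $M_\ee$-$M_{\ee'}$-bimodule of finite index. Its left and right dimensions are equal to the same integer $d$. There are a $d$-dimensional quantum isomorphism $u$ and an isomorphism of right modules $\cH\cong L^2(M_{\ee'})\otimes\CC^d$ under which $a_v$ acts as
\[\sum_{w\in W}\theta_{vw},\qquad\textnormal{with }\theta_{vw}\textnormal{ a unitary of }L(\la b_w\ra)\otimes u_{vw}M_d(\CC)u_{vw}.\]
The bimodule determines $u$ up to unitary equivalence, and every finite-dimensional $u$ occurs. In particular, $M_\ee$ and $M_{\ee'}$ are virtually isomorphic if and only if there is a finite-dimensional quantum isomorphism from $\ee$ to $\ee'$.
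\end{theorem}

For $\ee=\ee'$, this says that a finite index symmetry of $M_\ee$ permutes the algebras of the single variables according to a representation of $C(S_n^\ee)$.

To reach the infinite-dimensional representations, we use a notion of Ishan, Peterson and Ruth \cite{IPR}. Two countable groups are \emph{von Neumann equivalent} if they have commuting trace preserving actions on a semifinite von Neumann algebra, each with a fundamental domain of finite trace. A \emph{fundamental domain} is a projection whose translates sum to $1$. For abelian algebras, this is Gromov's measure equivalence.

\begin{theorem}[Sect. \ref{SectSym}]\label{MainVNE}
Let $\ee,\ee'$ be rigid. The groups $\FF_n^\ee$ and $\FF_{n'}^{\ee'}$ are von Neumann equivalent if and only if there is a tracial quantum isomorphism from $\ee$ to $\ee'$.
\end{theorem}

For rigid graphs without $4$-cycles, this happens exactly if every planar graph has as many homomorphisms to $\ee$ as to $\ee'$ (Corollary \ref{CorPlanar}). In contrast to measure equivalence, the classification is not effective.

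\begin{theorem}[Sect. \ref{SectEx}]\label{MainUndec}
No algorithm decides whether two given right-angled Artin groups are von Neumann equivalent, and none decides whether their factors are virtually isomorphic. There are von Neumann equivalent right-angled Artin groups whose factors are not virtually isomorphic.
\end{theorem}

\begin{theorem}[Sect. \ref{SectEx}]\label{MainGroups}
There are ICC groups $G_1,G_2$, each containing a right-angled Artin group with index $16$, such that:
\begin{itemize}
\item[(a)] There is a trace preserving $^*$-isomorphism $\CC[G_1]\cong\CC[G_2]$. Hence the full and the reduced $C^*$-algebras are isomorphic, and $L(G_1)\cong L(G_2)$.
\item[(b)] $G_1$ and $G_2$ are neither measure equivalent nor quasi-isometric.
\end{itemize}
\end{theorem}

Thus von Neumann equivalence is strictly coarser than measure equivalence, a point left open in \cite{IPR}. Also, isomorphism of group factors does not imply measure equivalence, which is one direction of a question of Shlyakhtenko (see \cite{CI} for the other one). An isomorphism $L(\FF_2)\cong L(\FF_\infty)$ would have these two consequences as well. Our examples are independent of the free group factor problem, and we claim no priority for the bare existence of a counterexample.

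The plan of passing to extension graphs and separating them by stars is taken from \cite{Hua,HH}. As in the work on graph products cited above, the analytic input is a theorem on normalizers in amalgamated free products, for which we use \cite{Vae}. The new steps are the construction of a \emph{quantum} isomorphism of the extension graphs (Section \ref{SectExt}) and its descent to the finite graphs (Section \ref{SectDesc}).

\section{Preliminaries on the groups $\FF_n^\ee$}

Throughout, we put $\Gamma:=\FF_n^\ee$ and $\Lambda:=\FF_{n'}^{\ee'}$. All statements in this section apply to both groups. For $S\subset V$, let $\Gamma_S$ be the subgroup generated by $a_v$, $v\in S$. We use the following standard facts, see \cite{Ser,Cha,Hag}.
\begin{itemize}
\item We have $\Gamma_S\cap\Gamma_T=\Gamma_{S\cap T}$ and $\Gamma=\Gamma_{V\setminus\{v\}}*_{\Gamma_{\lk(v)}}\Gamma_{\st(v)}$. The centralizer of $a_v^m$, $m\neq0$, is $\Gamma_{\st(v)}$.
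\item A word in the letters $a_v^{\pm1}$ fails to be geodesic if and only if it contains two mutually inverse letters $a_v^{\pm1}$, $a_v^{\mp1}$ with only letters from $\st(v)$ between them.
\item The Cayley graph of $\Gamma$ is the $1$-skeleton of a CAT(0) cube complex in which the cosets $g\Gamma_S$ are convex. Disjoint convex sets are separated by a hyperplane. Finitely many pairwise intersecting convex sets have a common vertex.
\end{itemize}
Killing the generators outside $S$ is a retraction of $\Gamma$ onto $\Gamma_S$. Applying it, we see:
\begin{equation}\label{EqInt}
\Gamma_S\cap g\Gamma_Tg^{-1}\textnormal{ is conjugate to a subgroup of }\Gamma_{S\cap T}.
\end{equation}
Under (R1), no $\st(v)$ is all of $V$. So only the identity centralizes a power of every generator, and $M_\ee$ is a II$_1$ factor.

\begin{definition}[\cite{KK}]
The \emph{extension graph} $V^e$ has as vertices the elements $ga_vg^{-1}$ of $\Gamma$. Two distinct vertices are adjacent, written $y\sim y'$, if they commute. We call $v$ the \emph{type} of $ga_vg^{-1}$. We identify $v$ with $a_v$, write $g\cdot y:=gyg^{-1}$, and call the subsets $g\cdot V$ the \emph{chambers}.
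\end{definition}

The type is well defined, by abelianizing. We write $\st(y)$ for the star of $y$ in $V^e$; the star in $V$ is meant whenever it indexes a subgroup. The description of centralizers has the following consequences.
\begin{itemize}
\item We have $\la y\ra\cap\la y'\ra=\{1\}$ for $y\neq y'$.
\item If $y'\notin\st(y)$, the vertices $y^m\cdot y'$, $m\in\ZZ$, are distinct.
\item Adjacent vertices lie in a common chamber. Indeed, if $ga_{v'}g^{-1}$ lies in $\Gamma_{\st(v)}$, we may replace $g$ by its retraction to $\Gamma_{\st(v)}$.
\end{itemize}

Label the edge of the Cayley graph from $g$ to $ga_v$ by $g\cdot v\in V^e$. Opposite edges of a square have the same label. We may therefore define the \emph{level} $\ell_y(g)\in\ZZ$ as the signed number of edges labelled $y$ on any path from $1$ to $g$. We have $\ell_y(yg)=\ell_y(g)+1$.

Put $C_y:=\{g\;|\;y\in g\cdot V\}$. If $y$ has type $v$, this is a coset of $\Gamma_{\st(v)}$. It contains all edges labelled $y$, and all its edges have labels in $\st(y)$. So for $y'\notin\st(y)$ the function $\ell_y$ is constant on $C_{y'}$, and we denote its value by $\ell_y(y')$.

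\begin{lemma}\label{LemLevel}
\begin{itemize}
\item[(a)] If $y',y''\notin\st(y)$ are adjacent, then $\ell_y(y')=\ell_y(y'')$.
\item[(b)] Let $S\subset V^e$ be finite. If for every $y\in V^e$ the function $\ell_y$ is constant on $S\setminus\st(y)$, then $S$ lies in a chamber.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The sets $C_{y'}$ and $C_{y''}$ intersect.

(b) It suffices to show that $C_{y'}$ and $C_{y''}$ intersect for $y',y''\in S$. Otherwise a hyperplane separates them; let $y$ be the label of its edges. Since $\Gamma_{\st(v)}=\la a_v\ra\times\Gamma_{\lk(v)}$, the edges labelled $y$ between two given consecutive levels form a single hyperplane. So the two sides are $\{\ell_y\leq k\}$ and $\{\ell_y>k\}$ for some $k$. If $y'\in\st(y)$, then $yC_{y'}=C_{y'}$ and $\ell_y$ takes all values on $C_{y'}$, which is impossible. The same applies to $y''$. Hence $y',y''\notin\st(y)$ and $\ell_y(y')\neq\ell_y(y'')$, a contradiction.
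\end{proof}

\begin{lemma}\label{LemRigid}
Let $\ee$ be rigid, $v\in V$ and $y\in V^e$.
\begin{itemize}
\item[(a)] The centralizer of $\Gamma_{\lk(v)}$ is $\la a_v\ra$. If $y\neq v$, then $v$ has a neighbour $t\in V$ with $t\notin\st(y)$.
\item[(b)] The graph $V\setminus\st(y)$ is nonempty and connected.
\item[(c)] Every $\Gamma_{\st(v)}$-invariant positive functional on $\ell^\infty(V^e)$ is a multiple of the evaluation at $v$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By (R1), the stars of the neighbours of $v$ in $V$ intersect in $\{v\}$. The only vertex of $V^e$ in $\la a_v\ra$ is $a_v$.

(b) Let $v$ be the type of $y$. If $a_t$ commutes with $y$, then $y\in\Gamma_{\st(t)}$, so $t\in\st(v)$. Hence $V\setminus\st(y)$ contains $V\setminus\st(v)$, which is nonempty and connected. By (R1), every neighbour of $v$ in $V$ has a neighbour in $V\setminus\st(v)$. Finally, if $v\notin\st(y)$, then $v$ has a neighbour in $V\setminus\st(y)$ by (a).

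(c) View the functional as a finitely additive measure. By (a), it suffices to show that $V^e\setminus\st(t)$ is null for every neighbour $t\in V$ of $v$. By (R1), $v$ has a neighbour $t'\in V\setminus\st(t)$. The sets
\[Z_t:=\{y\notin\st(t)\;|\;\ell_t(y)=0\}\]
and $Z_{t'}$ are null, since their translates under the powers of $a_t$ and $a_{t'}$ respectively are pairwise disjoint. We show that they cover $V^e\setminus\st(t)$.

Let $y\notin\st(t)$ with $\ell_t(y)\neq0$. Since $\ell_t(t')=0$, Lemma \ref{LemLevel}(a) gives $y\notin\st(t')$. Take a path from $1$ to some $g\in C_y$ and consider its last edge labelled $t$ or $t'$. If the label were $t'$, this edge would lie in $C_{t'}$, where $\ell_t=0$, and we would get $\ell_t(g)=0$. So the label is $t$, and the same argument gives $\ell_{t'}(g)=0$. Thus $y\in Z_{t'}$.
\end{proof}

\section{Couplings}

We treat bimodules and von Neumann equivalence at the same time. Let $\rho$ be the right regular representation of $\Lambda$.

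\begin{definition}
Let $\cM\neq0$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$. A unitary representation of $\Lambda$ in $\cM$ is \emph{cofinite} if there are a von Neumann algebra $R$ with a faithful normal finite trace $\tau$, a projection $P\in L(\Lambda)\bt R$ and a trace preserving isomorphism
\[\cM\cong P\big(B(\ell^2\Lambda)\bt R\big)P\]
under which $h\in\Lambda$ becomes $P(\rho_h\otimes1)$. A \emph{coupling} consists of commuting cofinite representations of $\Gamma$ and $\Lambda$ in $\cM$.
\end{definition}

We write group elements and their images in $\cM$ by the same letters.

\begin{example}\label{ExCoupling}
(a) A nonzero $M_\ee$-$M_{\ee'}$-bimodule $\cH$ of finite index gives a coupling with $\cM=B(\cH)$. Here $h\in\Lambda$ acts by right multiplication with $h^{-1}$, and $R$ is a matrix algebra.

(b) A von Neumann equivalence gives a coupling. Indeed, form the crossed product by $\Gamma\times\Lambda$ with the dual trace, and let $\cM$ be generated by the group unitaries and the two fundamental domains. If $q$ is the fundamental domain for $\Lambda$, the matrix units $h^{-1}qh'$ identify $\cM$ with $B(\ell^2\Lambda)\bt q\cM q$. The same applies to $\Gamma$.
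\end{example}

In both examples $\cM$ has separable predual, and we assume this in Sections \ref{SectExt} and \ref{SectDesc}.

The next construction is a version for two graphs of the de Finetti theorem in \cite{SW}. We will often use two immediate consequences of \eqref{EqRel}:
\begin{itemize}
\item $u_{vw}u_{v'w'}=0$ unless the pairs $(v,v')$ and $(w,w')$ are both equal, both adjacent, or both neither.
\item $u_{vw}$ and $u_{v'w'}$ commute if $v'\in\st(v)$ or $w'\in\st(w)$.
\end{itemize}

\begin{proposition}\label{PropForward}
Let $\ee,\ee'$ be arbitrary finite graphs and let $u$ be a quantum isomorphism over a tracial algebra $R$. Then
\[\theta(a_v):=\sum_w b_w\otimes u_{vw}\]
defines a unitary representation of $\Gamma$ in $\CC[\Lambda]\otimes R$. The element $\theta(g)$ is supported on elements of the same word length as $g$, and the spheres of any given radius in $\Gamma$ and $\Lambda$ have the same size. The projection $q:=e_{1,1}\otimes1\in B(\ell^2\Lambda)\bt R$ is a fundamental domain both for $\theta(\Gamma)$ and for $\rho(\Lambda)\otimes1$.
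\end{proposition}
\begin{proof}
The $\theta(a_v)$ are unitary, and by \eqref{EqRel} they commute for adjacent vertices. For a geodesic word $g=a_{v_1}^{k_1}\cdots a_{v_m}^{k_m}$ with $k_i=\pm1$ we have:
\[\theta(g)=\sum_{w_1,\ldots,w_m}b_{w_1}^{k_1}\cdots b_{w_m}^{k_m}\otimes u_{v_1w_1}\cdots u_{v_mw_m}\]
Suppose that a word in the $b$'s is not geodesic. Then there are $i<j$ with $w_i=w_j$, $k_i=-k_j$ and $w_l\in\st(w_i)$ for $i<l<j$. So $u_{v_iw_i}$ commutes with $u_{v_lw_l}$ for $i<l\leq j$. The coefficient thus vanishes unless $v_j=v_i$ and all these $v_l$ lie in $\st(v_i)$, which is excluded. This proves the statement on word lengths.

In particular, $q\theta(g)q=0$ for $g\neq1$. The projections $\theta(g)q\theta(g)^*$ are therefore orthogonal and of trace one. Those with $|g|=m$ lie under the projection $q_m$ onto the sphere of radius $m$ in $\Lambda$. Hence this sphere is at least as large as the one in $\Gamma$. The transpose of $u$ gives the opposite inequality. By faithfulness of the trace, the projections with $|g|=m$ sum to $q_m$.
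\end{proof}

\section{A quantum isomorphism of the extension graphs}\label{SectExt}

In this section and the next, $\ee$ and $\ee'$ are rigid and $\cM$ is a coupling. Our assumptions are symmetric in $\Gamma$ and $\Lambda$, so every statement may also be used with the groups interchanged. For infinite graphs, the sums in the definition of a quantum isomorphism are strong sums.

\subsection{Relative traces}

For a subgroup $K$ of $\Gamma\times\Lambda$, let $\cM^K$ be its commutant in $\cM$. Put $N:=L(\Lambda)\bt R$, and $N_K:=L(K)\bt R$ for $K\subset\Lambda$. Then $\cM^\Lambda=PNP$, and $\cM^K$ is the corner $P\la N,e_{N_K}\ra P$ of the basic construction. Its canonical trace is given in terms of matrix entries by:
\begin{equation}\label{EqTrace}
\Tr_K(X)=\sum_{h\in\Lambda/K}\tau(X_{h,h})
\end{equation}
The trace $\Tr_\Lambda$ is finite, and $\Tr_{\{1\}}=\Tr$. For $K\subset K'\subset\Lambda$ and positive $X\in\cM^K$, we read off from \eqref{EqTrace}:
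\begin{equation}\label{EqInd}
\Tr_{K'}\Big(\sum_{h\in K'/K}hXh^{-1}\Big)=\Tr_K(X)
\end{equation}
If the right hand side is finite, the sum is an integrable operator affiliated with $\cM^{K'}$.

Let $z\in\cM^\Lambda$ be a projection and let $A\subset z\cM^\Lambda z$ be a von Neumann subalgebra. We recall two notions.
\begin{itemize}
\item We write $A\prec N_K$ if $A'\cap z\cM^Kz$ contains a nonzero projection with finite $\Tr_K$ \cite[Thm. 2.1]{Pop}.
\item $A$ is \emph{amenable relative to} $N_K$ if $z\cM^Kz$ has an $A$-central positive functional extending $\Tr_\Lambda$ on $z\cM^\Lambda z$ \cite[Sect. 2]{OP}. This always holds for abelian $A$.
\end{itemize}

\begin{theorem}[{\cite[Thm. A]{Vae}}]\label{ThmVaes}
Let $N=N_1*_BN_2$ be a tracial amalgamated free product, $z\in N$ a nonzero projection and $A\subset zNz$ a von Neumann subalgebra which is amenable relative to one of the $N_i$. Let $Q$ be the von Neumann algebra generated by the normalizer of $A$ in $zNz$. Then $A\prec B$, or $Q\prec N_i$ for some $i$, or $Q$ is amenable relative to $B$.
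\end{theorem}

For subgroups $J\subset\Gamma$ and $K\subset\Lambda$ we define:
\begin{align*}
D(J,K)&:=\bigvee\{e\in\cM^{J\times K}\textnormal{ projection}\;|\;\Tr_K(e)<\infty\}\\
z(J,K)&:=\bigvee_{h\in\Lambda}D(J,hKh^{-1})
\end{align*}
These projections are central in $\cM^{J\times K}$ and in $\cM^{J\times\Lambda}$ respectively, being invariant under the unitaries of these algebras. For a projection $z\in\cM^{J\times\Lambda}$, we have $J''z\prec N_K$ if and only if $z\,z(J,K)\neq0$. Taking spectral projections of the sum in \eqref{EqInd}, we see that $z(J,K)$ increases with $K$. If $J$ is infinite, then $z(J,\{1\})=0$. Indeed, in the matrix picture over $\Gamma$, the diagonal entries of an element of $\cM^J$ are constant on the cosets of $J$.

\begin{lemma}\label{LemInt}
For $S,T\subset W$ we have $z(J,\Lambda_S)z(J,\Lambda_T)\leq z(J,\Lambda_{S\cap T})$.
\end{lemma}
\begin{proof}
Let $z\in\cM^{J\times\Lambda}$ be a nonzero projection under the left hand side. It suffices to show $z\,z(J,\Lambda_{S\cap T})\neq0$. Put $K_1:=\Lambda_S$. We find a conjugate $K_2$ of $\Lambda_T$ and projections $e_i\in\cM^{J\times K_i}$ with $\Tr_{K_i}(e_i)<\infty$, $e_1\leq z$ and $e_1e_2\neq0$.

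The operator $Y:=\sum_{h\in\Lambda/K_2}he_2h^{-1}$ is affiliated with $\cM^{J\times\Lambda}$. Let $z'$ be its spectral projection for $[0,c]$. For large $c$, the element $X:=e_1z'e_2z'e_1$ is nonzero. It commutes with $J$ and with $K:=K_1\cap K_2$. Since $K_1/K$ embeds in $\Lambda/K_2$, Equation \eqref{EqInd} gives:
\[\Tr_K(X)\leq\Tr_{K_1}(e_1z'Yz'e_1)\leq c\Tr_{K_1}(e_1)<\infty\]
A spectral projection of $X$ shows $zD(J,K)\neq0$, and we conclude by \eqref{EqInt}.
\end{proof}

\begin{lemma}\label{LemPsi}
Let $C\subset\Gamma$ and $K\subset\Lambda$ be subgroups and let $z\in\cM^{C\times\Lambda}$ be a projection. Let $\psi$ be a positive functional on $\cM^K$ which is invariant under conjugation by $C$ and restricts to $\Tr_\Lambda(z\,\cdot)$ on $\cM^\Lambda$. Then there is a positive $\Lambda$-equivariant map $\Psi:\ell^\infty(\Lambda/K)\to\cM^C$ with $\Psi(1)=z$.
\end{lemma}
\begin{proof}
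Let $\mathfrak n$ be the left ideal of all $\xi\in\cM$ for which $\sum_{h\in\Lambda}h^{-1}\xi^*\xi h$ is bounded. It lies in $L^2(\cM)$ by \eqref{EqInd}. It is dense there, as we see by multiplying $\xi\in\cM\cap L^2(\cM)$ from the right with spectral projections of this sum. For $f\geq0$ in $\ell^\infty(\Lambda/K)$ and $\xi,\eta\in\mathfrak n$ put:
\[B_f(\xi,\eta):=\psi\Big(\sum_{h\in\Lambda}f(hK)\,h^{-1}\eta^*\xi h\Big)\]
The sum converges weakly to an element of $\cM^K$. By \eqref{EqInd} we have $B_1(\xi,\xi)=\Tr(\xi^*\xi z)$, so $0\leq B_f(\xi,\xi)\leq\|f\|\,\|\xi\|_2^2$. Moreover, $B_f(m\xi,\eta)=B_f(\xi,m^*\eta)$ for $m\in\cM$. Hence there is a unique positive $\Psi(f)\in\cM$ with $B_f(\xi,\eta)=\Tr(\eta^*\xi\Psi(f))$. Multiplying $\xi$ and $\eta$ from the right by elements of $C$ and of $\Lambda$ yields $\Psi(f)\in\cM^C$ and the equivariance.
\end{proof}

\subsection{Locating the single variables}

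\begin{proposition}\label{PropLocate}
For every $y\in V^e$ we have $\bigvee_{x\in W^e}D(\la y\ra,\la x\ra)=1$.
\end{proposition}
\begin{proof}
After conjugation, we may assume $y=v\in V$. Put $J:=\la a_v\ra$ and $C:=\Gamma_{\st(v)}$. For $w\in W$ define:
\[z_w:=1-z(J,\Lambda_{W\setminus\{w\}})\]
These projections are central in $\cM^{J\times\Lambda}$. So they commute with each other and with $C$. By Lemma \ref{LemInt} we have $\prod_w(1-z_w)\leq z(J,\{1\})=0$.

\emph{Step 1: An invariant functional on $z_w$.}

Fix $w$ and put $K:=\Lambda_{\st(w)}$. We claim that for every projection $z\leq z_w$ in $\cM^{C\times\Lambda}$ there is a functional $\psi$ as in Lemma \ref{LemPsi}. By a maximality argument, it suffices to find one for some nonzero subprojection of each nonzero $z$.

Apply Theorem \ref{ThmVaes} to $A:=J''z$ and to the decomposition of $N$ given by $\Lambda=\Lambda_{W\setminus\{w\}}*_{\Lambda_{\lk(w)}}K$. Note that $Q$ contains $Cz$. We have $A\not\prec N_{\Lambda_{W\setminus\{w\}}}$ by the choice of $z$, so two possibilities remain.

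If $Q$ is amenable relative to $N_{\Lambda_{\lk(w)}}$, we restrict the central functional to $\cM^K$. If $Q\prec N_K$, there is a nonzero projection $e\leq z$ in $\cM^{C\times K}$ with $\Tr_K(e)<\infty$. The restriction of $\Tr_K(e\cdot e)$ to $\cM^\Lambda$ has a density $Y=zYz$ affiliated with $\cM^{C\times\Lambda}$. Choose $\delta>0$ such that its spectral projection $z'$ for $[\delta,\infty)$ is nonzero, and put $T:=z'Y^{-1/2}$. Then $\Tr_K(eT\cdot Te)$ is a functional as required for $z'$.

\emph{Step 2: The same step for $\Lambda$.}

Now interchange the groups and start from the vertex $w$. We obtain commuting projections in $\cM^{\Gamma\times K}$, indexed by $V$, with supremum $1$. Pass to orthogonal subprojections summing to $1$, apply Step 1 and Lemma \ref{LemPsi} to each, and add the resulting maps. Since $V^e$ is the disjoint union of the sets $\Gamma/\Gamma_{\st(t)}$, $t\in V$, this gives a unital positive $\Gamma$-equivariant map:
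\[\Phi:\ell^\infty(V^e)\to\cM^K\]

\emph{Step 3: The projections $z_w$ are orthogonal.}

Assume $z:=z_wz_{w'}\neq0$ for some $w'\neq w$. Let $\psi$ be the functional on $\cM^K$ from Step 1 for this $z$. Then $\psi\circ\Phi$ is nonzero and $C$-invariant. By Lemma \ref{LemRigid}(c) we get $\psi(\Phi(\delta_v))>0$. As $\psi(1-z)=0$, it follows that:
\[Y:=z\Phi(\delta_v)z\neq0\]
This element commutes with $C$ and with $K$. The translates of $\Phi(\delta_v)$ over $\Gamma/C$ have sum at most $1$, so $\Tr_C(Y)<\infty$ by \eqref{EqInd} for $\Gamma$. Hence $\Tr_C(Y\,\cdot)$ is a positive functional on $\cM^C$. It is invariant under conjugation by $K$, and it does not vanish at $z$.

Step 1 for $w'$ and Lemma \ref{LemPsi} give a positive $\Lambda$-equivariant map $\Psi:\ell^\infty(\Lambda\cdot w')\to\cM^C$ with $\Psi(1)=z$. So $\Tr_C(Y\Psi(\cdot))$ is a nonzero $K$-invariant positive functional on the vertices of type $w'$. This contradicts Lemma \ref{LemRigid}(c) for $\ee'$.

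\emph{Step 4: Conclusion.}

We have $\sum_wz_w=1$. By Lemma \ref{LemInt},
\[z_w=\prod_{w'\neq w}(1-z_{w'})\leq z(J,\la b_w\ra).\qedhere\]
\end{proof}

\begin{theorem}\label{ThmExt}
The projections $U_{y,x}:=D(\la y\ra,\la x\ra)$ form a quantum isomorphism from $V^e$ to $W^e$. They are unchanged when the roles of $\Gamma$ and $\Lambda$ are interchanged. For $g\in\Gamma$ and $h\in\Lambda$ we have:
\[gU_{y,x}g^{-1}=U_{g\cdot y,x},\qquad hU_{y,x}h^{-1}=U_{y,h\cdot x}\]
\end{theorem}
\begin{proof}
The equivariance is clear from the definition. Let $U'_{y,x}$ be defined like $U_{y,x}$, but with $\Tr_{\la y\ra}$ in place of $\Tr_{\la x\ra}$. Proposition \ref{PropLocate} gives $\bigvee_xU_{y,x}=1$ and $\bigvee_yU'_{y,x}=1$.

\emph{Step 1: $U_{y,x}U'_{y',x}=0$ for $y\neq y'$.}

Let $e\in\cM^{\la y\ra\times\la x\ra}$ and $f\in\cM^{\la y'\ra\times\la x\ra}$ be projections with $\Tr_{\la x\ra}(e)<\infty$ and $\Tr_{\la y'\ra}(f)<\infty$. Use the matrix picture over $\Gamma$. The diagonal entry of $y^mfy^{-m}$ at $g$ is the one of $f$ at $gy^m$, and the cosets $gy^m\la y'\ra$ are distinct. By \eqref{EqTrace}, the traces of these entries tend to $0$ as $m\to\infty$. Thus the projections $y^mfy^{-m}\in\cM^{\la x\ra}$ tend to $0$ $\sigma$-weakly. Therefore:
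\[\Tr_{\la x\ra}(ef)=\Tr_{\la x\ra}(e\,y^mfy^{-m})\longrightarrow0\]
So $ef=0$.

\emph{Step 2: Rows and columns.}

Both $U_{y,x}$ and $U'_{y,x}$ are central in $\cM^{\la y\ra\times\la x\ra}$. By Step 1, the projection $U_{y,x}(1-U'_{y,x})$ is orthogonal to all $U'_{y',x}$, so it is zero. By symmetry, $U=U'$. Now Step 1 and its symmetric version show that columns and rows consist of orthogonal projections. Hence they sum to $1$.

\emph{Step 3: The relations \eqref{EqRel}.}

Let $y\sim y'$. If $x\sim x'$, then $U_{y',x'}$ lies in $\cM^{\la y\ra\times\la x\ra}$, so it commutes with $U_{y,x}$. If $x=x'$, the product vanishes by Step 2.

If $x'\notin\st(x)$, the projections $U_{y',x^m\cdot x'}$, $m\in\ZZ$, are orthogonal and lie in $\cM^{\la y\ra}$. Let $e\in\cM^{\la y\ra\times\la x\ra}$ be a projection with $\Tr_{\la y\ra}(e)<\infty$. The numbers $\Tr_{\la y\ra}(eU_{y',x^m\cdot x'})$ are summable, and they do not depend on $m$. So they vanish, and $U_{y,x}U_{y',x'}=0$. The case $x\sim x'$ and $y\not\sim y'$ is symmetric.
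\end{proof}

\section{Descent to the finite graphs}\label{SectDesc}

Under rigidity, a classical isomorphism of extension graphs maps chambers to chambers, since no star separates a chamber. The following statement is the substitute for noncommuting entries.

\begin{proposition}\label{PropChamber}
Let $v_1,\ldots,v_m\in V$ and $x_1,\ldots,x_m\in W^e$. If the product $U_{v_1,x_1}\cdots U_{v_m,x_m}$ is nonzero, then $x_1,\ldots,x_m$ lie in a common chamber.
\end{proposition}
\begin{proof}
Fix $x\in W^e$ and $k\in\ZZ$, and let $\mathcal S$ be the set of all $x'\notin\st(x)$ with $\ell_x(x')=k$. For $y\in V^e$ and $v\in V$ put:
\[p_y:=U_{y,x},\qquad f_v:=\sum_{x'\in\mathcal S}U_{v,x'}\]
If $v\in\st(y)$, then $p_yf_v=f_vp_y=0$.

\emph{Step 1: $p_yf_v$ does not depend on $v\in V\setminus\st(y)$.}

By Lemma \ref{LemRigid}(b), it suffices to compare adjacent vertices $v,v'$. Then $f_v$ and $f_{v'}$ commute. The product $f_v(1-f_{v'})$ is the sum of the projections $U_{v',x''}U_{v,x'}$ with $x'\in\mathcal S$, $x''\notin\mathcal S$ and $x'\sim x''$. By Lemma \ref{LemLevel}(a), we have $x''\in\st(x)$ in each term. Since $v'\notin\st(y)$, it follows that $p_yU_{v',x''}=0$. Hence $p_yf_v=p_yf_vf_{v'}$, and by symmetry this equals $p_yf_{v'}$.

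\emph{Step 2: Definition of a selfadjoint operator $T$.}

Choose $v(y)\in V\setminus\st(y)$ for each $y$, and put:
\[T:=\sum_{y\in V^e}p_yf_{v(y)}\]
This operator is bounded, as $V$ is finite. By Step 1, $p_yT=p_yf_v$ for every $v\in V\setminus\st(y)$.

Let $y,y'\in V^e$. If some $v\in V$ lies in neither star, then $p_yTp_{y'}=p_yf_vp_{y'}=(p_{y'}Tp_y)^*$. Otherwise $v(y)\in\st(y')$ and $v(y')\in\st(y)$, so both $p_yTp_{y'}$ and $p_{y'}Tp_y$ vanish. Hence $T=T^*$.

\emph{Step 3: $T$ commutes with $p:=U_{v,x'}$ for all $v\in V$, $x'\in W^e$.}

It suffices to prove $pT=pTp$. There are three cases.

If $x'\notin\st(x)$, then $pp_y=0$ for $y\in\st(v)$. Therefore:
\begin{equation}\label{EqT}
pT=\sum_{y\notin\st(v)}pp_yf_v=pf_v=\begin{cases}p&\textnormal{if }x'\in\mathcal S\\0&\textnormal{otherwise}\end{cases}
\end{equation}

If $x'\sim x$, then $pp_y=0$ unless $y\sim v$. For such $y$, Lemma \ref{LemRigid}(a) gives a neighbour $t\in V\setminus\st(y)$ of $v$. We have $pp_yT=pp_yf_t$, and $p$ commutes with $p_y$ and with $f_t$. So $pp_yT=pp_yTp$, and we sum over $y$.

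If $x'=x$, then $p=p_v$. For $y\neq v$, choose $t$ as in the previous case. Then $p_yTp_v=p_yf_tp_v=0$. Taking adjoints gives $p_vTp_y=0$.

\emph{Step 4: Conclusion.}

Let $\Pi\neq0$ be the given product. Suppose $x_i\in\mathcal S$ and $x_j\notin\mathcal S\cup\st(x)$. Moving $T$ to the $i$-th and to the $j$-th factor, we obtain both $T\Pi=\Pi$ and $T\Pi=0$ from \eqref{EqT}. This is impossible. As $x$ and $k$ were arbitrary, Lemma \ref{LemLevel}(b) applies.
\end{proof}

Let $\mathcal U$ be the von Neumann algebra generated by all $U_{v,x}$ with $v\in V$ and $x\in W^e$. For $h\in\Lambda$, let $E_h$ be the largest projection of $\cM$ which commutes with $\mathcal U$ and annihilates $U_{v,x}$ for all $v\in V$ and $x\notin h\cdot W$. It is the complement of the join of the central supports in $\mathcal U$ of these $U_{v,x}$, so it is central in $\mathcal U$. We put $E:=E_1$ and note that $E_h=hEh^{-1}$.

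\begin{theorem}\label{ThmDesc}
The projection $E$ has finite trace and is a fundamental domain for both $\Gamma$ and $\Lambda$. The elements $u_{vw}:=U_{v,w}E$, $v\in V$, $w\in W$, form a quantum isomorphism from $\ee$ to $\ee'$ over $E\cM E$.
\end{theorem}
\begin{proof}
Let $Z\neq0$ be a central projection of $\mathcal U$. Among all products $\Pi=U_{v_1,x_1}\cdots U_{v_m,x_m}$ with $\Pi Z\neq0$, choose one for which $S:=\{x_1,\ldots,x_m\}$ is as large as possible. By Proposition \ref{PropChamber}, such a choice exists and $S\subset h\cdot W$ for some $h$. By maximality, $U_{v,x}\,\mathcal U\,\Pi Z=0$ for all $x\notin S$. So the central support of $\Pi Z$ lies under $ZE_h$. This proves $\bigvee_hE_h=1$, and in particular $E\neq0$.

The rows of $u$ sum to $E$, and its columns consist of orthogonal projections. Summing all entries gives $nE\leq n'E$. By symmetry, $n=n'$. Hence the columns sum to $E$ as well, and $u$ is a quantum isomorphism.

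If $h\neq1$, then some $w\in W$ is not in $h\cdot W$, since otherwise $h$ would centralize all generators. The projection $\sum_{v\in V}U_{v,w}$ dominates $E$ and annihilates $E_h$. So the $E_h$ are orthogonal, and $E$ is a fundamental domain for $\Lambda$. By \eqref{EqInd}, $\Tr(E)=\Tr_\Lambda(1)<\infty$.

Let $E'$ be defined like $E$ with the groups interchanged. Since the columns of $u$ sum to $E$, we have $U_{y,w}E=0$ for $w\in W$ and $y\notin V$. Also, $E$ commutes with $U_{v,w}$ for $v\in V$. Hence $E\leq E'$, and $E=E'$ by symmetry.
\end{proof}

\section{Symmetries of $\ee$-independence}\label{SectSym}

\begin{proof}[Proof of Theorem \ref{MainVNE}]
One direction is Proposition \ref{PropForward}. The other one is Example \ref{ExCoupling}(b) together with Theorem \ref{ThmDesc}, since $E\cM E$ is tracial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainBimod}]
We apply Theorem \ref{ThmDesc} to $\cM=B(\cH)$.

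\emph{Step 1: The dimensions.}

The space $E\cH$ has finite dimension $d$. Since $E$ is a fundamental domain for both groups, both dimensions of $\cH$ equal $d$. We identify $\cH$ with $\ell^2\Lambda\otimes E\cH$ as a right module, so that $\Gamma$ acts by elements of $M_{\ee'}\otimes M_d(\CC)$.

Let $P_{vw}$ be the sum of the $U_{v,x}$ over all $x$ of type $w$. It commutes with $\Lambda$ and with $E$, and $P_{vw}E=u_{vw}$. So $P_{vw}=1\otimes u_{vw}$. It also commutes with $a_v$, and we put $\theta_{vw}:=a_vP_{vw}$.

\emph{Step 2: The support of $\theta_{vw}$.}

Assume that $\eta:=E_ha_vU_{v,w}E$ is nonzero. We have to show $h\in\la b_w\ra$. Since $U_{v,w}\eta=\eta=E_h\eta$, we have $w\in h\cdot W$, that is, $h\cdot w=w$.

Let $w'\in W$ be a neighbour of $w$ and put $x:=h\cdot w'$. As $\sum_{t\in V}U_{t,x}E_h=E_h$, there is $t\in V$ with $U_{t,x}\eta\neq0$. Then $U_{t,x}U_{v,w}\neq0$ and $x\sim w$, so $t\sim v$. Thus $U_{t,x}$ commutes with $E_h$, $a_v$ and $U_{v,w}$, and we infer $U_{t,x}E\neq0$. This forces $x\in W$, so $x=w'$. Hence $h$ centralizes $\Lambda_{\lk(w)}$, and Lemma \ref{LemRigid}(a) applies.

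\emph{Step 3: Uniqueness and existence of $u$.}

Suppose that $\cH$ is given in the form of the theorem, with some $\tilde u$. The subspace $\ell^2(\la b_w\ra)\otimes\tilde u_{vw}\CC^d$ reduces $a_v$ and $b_w$, and it has finite dimension over $L(\la b_w\ra)$. So it lies in the range of $U_{v,w}$. By orthogonality of the rows, $U_{v,x}$ acts on $\delta_1\otimes\CC^d$ as $\tilde u_{vx}$ for $x\in W$ and as zero otherwise. Hence $\delta_1\otimes\CC^d\subset E\cH$. Equality holds by dimension, and $\tilde u$ is equivalent to $u$.

Finally, Proposition \ref{PropForward} with $R=M_d(\CC)$ produces a bimodule of finite index from every $d$-dimensional quantum isomorphism.
\end{proof}

\begin{remark}
The case $d=1$ shows that $M_\ee$ has trivial fundamental group for rigid $\ee$. Moreover, every automorphism of $M_\ee$ is composed of an inner one, a graph automorphism, and automorphisms of the algebras $L(\la a_v\ra)$. Compare \cite{HI} for results of this kind.
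\end{remark}

\begin{remark}
Neither (R1) nor (R2) can be dropped from our theorems. A quantum isomorphism forces $n=n'$. But the free groups $\FF_2$ and $\FF_3$ are commensurable, and their graphs satisfy (R2). The group of the pentagon contains with index two the group of the double of the pentagon along a star, and both graphs satisfy (R1).
\end{remark}

\begin{corollary}\label{CorPlanar}
Let $\ee,\ee'$ be rigid and without $4$-cycles as subgraphs. Then $\FF_n^\ee$ and $\FF_{n'}^{\ee'}$ are von Neumann equivalent if and only if every planar graph has the same number of homomorphisms to $\ee$ and to $\ee'$.
\end{corollary}
\begin{proof}
By Man\v cinska and Roberson \cite{MR}, these numbers agree if and only if there is a matrix $u$ over a tracial algebra with all properties of a quantum isomorphism except possibly the first line of \eqref{EqRel}. That line is now automatic, by an argument as in \cite{Sch}.

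Let $v\sim v'$, $w\sim w'$ and $w''\neq w$. If $w''\not\sim w'$, then $u_{vw}u_{v'w'}u_{vw''}=0$. Otherwise $w'$ is the only common neighbour of $w$ and $w''$, and this product equals $\sum_tu_{vw}u_{v't}u_{vw''}=0$. So $u_{vw}u_{v'w'}=u_{vw}u_{v'w'}u_{vw}$ is selfadjoint.
\end{proof}

\section{Examples from linear systems}\label{SectEx}

Consider a system of linear equations $\sum_{i\in I_c}s_i=\beta_c$ over $\ZZ/2\ZZ$, with all $I_c\neq\emptyset$. An \emph{operator solution} in $R$ consists of selfadjoint unitaries $Z_i\in R$ which commute within each $I_c$ and satisfy $\prod_{i\in I_c}Z_i=(-1)^{\beta_c}$. The first step of the following proof is a variant of the construction in \cite{Ats}.

\begin{lemma}\label{LemSystem}
From a linear system one can compute rigid graphs $\ee,\ee'$ such that for every $R$, there is a quantum isomorphism from $\ee$ to $\ee'$ over $R$ if and only if the system has an operator solution in $R$.
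\end{lemma}
\begin{proof}
\emph{Step 1: Coloured graphs.}

Let $X_\beta$ have the vertices $(i,s)$ with $s\in\ZZ/2\ZZ$, and $(c,\sigma)$ with $\sigma\in(\ZZ/2\ZZ)^{I_c}$ solving equation $c$. Join $(c,\sigma)$ to $(i,\sigma_i)$ for $i\in I_c$. The first coordinate of a vertex is its colour. Given an operator solution, put
\begin{align*}
u_{(i,s),(i,s')}&:=\tfrac12\big(1+(-1)^{s+s'}Z_i\big),\\
u_{(c,\sigma),(c,\sigma')}&:=\prod_{i\in I_c}u_{(i,\sigma_i),(i,\sigma'_i)},
\end{align*}
and let all entries between different colours be zero. This is a quantum isomorphism from $X_0$ to $X_\beta$. Indeed, the entries of colour $c$ are the joint spectral projections of the $Z_i$, $i\in I_c$.

Conversely, let $u$ be a quantum isomorphism which vanishes between different colours. Put $Z_i:=u_{(i,0),(i,0)}-u_{(i,0),(i,1)}$. For $i\in I_c$, the relations \eqref{EqRel} give $Z_i=\sum_\sigma(-1)^{\sigma_i}u_{(c,0),(c,\sigma)}$. So the $Z_i$ form an operator solution.

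\emph{Step 2: Removing the colours.}

Adding unused variables, we may number the colours $1,\ldots,r$ with $r\geq4$. Let $m$ be the common number of vertices of $X_0$ and $X_\beta$. To each graph add two vertices, the \emph{hubs}. Join every old vertex of colour $j$ to each hub by $jm$ new paths of length three with disjoint interiors. Call the resulting graphs $\ee$ and $\ee'$.

The interior vertices of the paths have degree $2$. The vertices of colour $j$ have degree in $[2jm,(2j+1)m)$, and the hubs have degree at least $mr(r+1)/2\geq(2r+1)m$. A quantum isomorphism vanishes between vertices of different degrees, because:
\[\deg(v)\,u_{vw}=u_{vw}\sum_{v'\sim v,\ w'\sim w}u_{v'w'}=\deg(w)\,u_{vw}\]
So it restricts to a colour preserving one from $X_0$ to $X_\beta$.

Conversely, we may extend a colour preserving $u$. Use the entry $u_{vw}$ between the vertices in the same position on corresponding paths at $v$ and $w$, the entry $1$ between corresponding hubs, and zero elsewhere. The new relations follow from orthogonality in the rows and columns of $u$.

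\emph{Step 3: Rigidity.}

Every vertex lies on at least two new edges, and no new edge lies on a cycle of length less than six. This gives (R1).

If we remove the star of an old vertex, some old vertex remains and connects the hubs, and every remaining vertex is connected to a hub. The same holds for the star of an interior vertex adjacent to an old vertex. Any other star contains exactly one hub and no old vertex, and then every remaining vertex is connected to the other hub. This gives (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainUndec}]
A linear system has an operator solution in a tracial algebra if and only if its game has a perfect commuting operator strategy \cite{CLS}. It has one in a matrix algebra if and only if the game has a perfect finite-dimensional strategy \cite{CM}. Slofstra proved that the first property is undecidable and does not imply the second \cite{Sl1}, and that the second is undecidable \cite{Sl2}. Combine this with Lemma \ref{LemSystem} and Theorems \ref{MainBimod} and \ref{MainVNE}.
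\end{proof}

Our last proof is a cocycle twist by a finite group. For the role of such twists in the theory of quantum graph isomorphisms, see \cite{MRV}.

\begin{proof}[Proof of Theorem \ref{MainGroups}]
\emph{Step 1: The groups.}

We use the magic square \cite{Mer}. Nine variables are arranged in a square. All rows and the first two columns sum to $0$, and the last column sums to $1$. There is no scalar solution, but the Pauli matrices give an operator solution in $M_4(\CC)$:
\[(Z_i)=\begin{pmatrix}\sigma_1\otimes1&1\otimes\sigma_1&\sigma_1\otimes\sigma_1\\1\otimes\sigma_3&\sigma_3\otimes1&\sigma_3\otimes\sigma_3\\\sigma_1\otimes\sigma_3&\sigma_3\otimes\sigma_1&\sigma_2\otimes\sigma_2\end{pmatrix}\]
Lemma \ref{LemSystem} provides non-isomorphic rigid graphs $\ee,\ee'$ and a $4$-dimensional quantum isomorphism $u$.

Let $H:=(\ZZ/2\ZZ)^4$, and let $\pi$ be its projective representation by the sixteen tensor products of $1,\sigma_1,\sigma_2,\sigma_3$. For $k\in H$ we have $\pi(k)Z_i\pi(k)^*=(-1)^{k(i)}Z_i$, where $k(\cdot)$ solves the homogeneous system. Translation by $k(\cdot)$ defines faithful actions of $H$ on $X_0$ and $X_\beta$, which extend to $\ee$ and $\ee'$. The formulas for $u$ show:
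\begin{equation}\label{EqEquiv}
u_{kv,w}=u_{v,kw}=\pi(k)u_{vw}\pi(k)^*
\end{equation}

Put $G_1:=\Gamma\rtimes H$ and $G_2:=\Lambda\rtimes H$. An element with finite conjugacy class centralizes a power of each generator of $\Gamma$ or $\Lambda$. Abelianizing this subgroup shows that its component in $H$ is trivial, and so the element is trivial. Thus both groups are ICC.

The groups $\Gamma$ and $\Lambda$ are not isomorphic \cite{Dro} and have finite outer automorphism groups. So they are neither measure equivalent \cite{HH} nor quasi-isometric \cite{Hua}. Both relations are insensitive to finite index, which proves (b).

\emph{Step 2: The isomorphism.}

Let $\theta$ be as in Proposition \ref{PropForward}. By \eqref{EqEquiv}, conjugation by $k\otimes1$ and conjugation by $1\otimes\pi(k)$ both send $\theta(a_v)$ to $\theta(a_{kv})$. We obtain a $^*$-homomorphism
\[\Theta:\CC[G_1]\to\CC[G_2]\otimes M_4(\CC),\qquad gk\mapsto\theta(g)(k\otimes1).\]
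Its range commutes with all $k\otimes\pi(k)$, since $H$ is abelian of exponent two. It preserves the canonical traces, by the statement on word lengths in Proposition \ref{PropForward}.

For each character $\chi$ of $H$, the projective representation $\chi\pi$ is conjugate to $\pi$ by one of the $\pi(k)$. So there is a unitary $\Omega\in\CC[H]\otimes M_4(\CC)$ with $\Omega(k\otimes\pi(k))\Omega^*=1\otimes\pi(k)$ for all $k$. The $\pi(k)$ span $M_4(\CC)$. Hence $\Omega\Theta(\cdot)\Omega^*$ takes values in $\CC[G_2]\otimes1$.

This map is trace preserving and thus injective. It sends the span of the elements $gk$ with $|g|=m$ into the span of the elements $hk$ with $|h|=m$. These spaces have the same finite dimension by Proposition \ref{PropForward}. So the map is onto, which proves (a).
\end{proof}

\section{Open questions}

\subsection{About graphs which are not rigid}

Theorem \ref{ThmExt} does not use (R2). Under (R1) alone, does the existence of a suitable quantum isomorphism of the extension graphs characterize von Neumann equivalence? Without (R1), our method gives no classification.

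\subsection{About the category of bimodules}

Theorem \ref{MainBimod} assigns a representation of $C(S_n^\ee)$ to each finite index bimodule of $M_\ee$. It would be interesting to describe the whole tensor category of these bimodules as a kind of wreath product by $S_n^\ee$.

\subsection{About the groups $G_1$ and $G_2$}

Our isomorphism of group algebras makes essential use of torsion. Are there torsion free groups with isomorphic complex group algebras which are not measure equivalent?

\begin{thebibliography}{SpW}

\bibitem[Ats]{Ats} A. Atserias, L. Man\v cinska, D. E. Roberson, R. \v S\'amal, S. Severini, A. Varvitsiotis, \emph{Quantum and non-signalling graph isomorphisms}, J. Combin. Theory Ser. B 136 (2019).
\bibitem[Bic]{Bic} J. Bichon, \emph{Quantum automorphism groups of finite graphs}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem[BCC]{BCC} M. Borst, M. Caspers, E. Chen, \emph{Rigid graph products}, preprint (2024).
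\bibitem[CF]{CF} M. Caspers, P. Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. 11 (2017).
\bibitem[Cha]{Cha} R. Charney, \emph{An introduction to right-angled Artin groups}, Geom. Dedicata 125 (2007).
\bibitem[ChF]{ChF} R. Charney, M. Farber, \emph{Random groups arising as graph products}, Algebr. Geom. Topol. 12 (2012).
\bibitem[CDD]{CDD} I. Chifan, M. Davis, D. Drimbe, \emph{Rigidity for von Neumann algebras of graph product groups I, II}, preprints (2022).
\bibitem[CI]{CI} I. Chifan, A. Ioana, \emph{On a question of D. Shlyakhtenko}, Proc. Amer. Math. Soc. 139 (2011).
\bibitem[CLS]{CLS} R. Cleve, L. Liu, W. Slofstra, \emph{Perfect commuting-operator strategies for linear system games}, J. Math. Phys. 58 (2017).
\bibitem[CM]{CM} R. Cleve, R. Mittal, \emph{Characterization of binary constraint system games}, Proc. ICALP (2014).
\bibitem[DV]{DV} D. Drimbe, S. Vaes, \emph{$W^*$-correlations of II$_1$ factors and embeddings of tensor products and graph products}, preprint (2025).
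\bibitem[Dro]{Dro} C. Droms, \emph{Isomorphisms of graph groups}, Proc. Amer. Math. Soc. 100 (1987).
\bibitem[Hag]{Hag} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).
\bibitem[HH]{HH} C. Horbez, J. Huang, \emph{Measure equivalence classification of transvection-free right-angled Artin groups}, J. \'Ec. polytech. Math. 9 (2022).
\bibitem[HI]{HI} C. Horbez, A. Ioana, \emph{Rigidity for graph product von Neumann algebras}, preprint (2025).
\bibitem[Hua]{Hua} J. Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017).
\bibitem[IPR]{IPR} I. Ishan, J. Peterson, L. Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. 438 (2024).
\bibitem[KK]{KK} S. Kim, T. Koberda, \emph{Embedability between right-angled Artin groups}, Geom. Topol. 17 (2013).
\bibitem[Lau]{Lau} M. Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. 52 (1995).
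\bibitem[MR]{MR} L. Man\v cinska, D. E. Roberson, \emph{Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs}, Proc. FOCS (2020).
\bibitem[Mer]{Mer} N. D. Mermin, \emph{Simple unified form for the major no-hidden-variables theorems}, Phys. Rev. Lett. 65 (1990).
\bibitem[Mlo]{Mlo} W. M\l otkowski, \emph{$\Lambda$-free probability}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 7 (2004).
\bibitem[MRV]{MRV} B. Musto, D. Reutter, D. Verdon, \emph{The Morita theory of quantum graph isomorphisms}, Comm. Math. Phys. 365 (2019).
\bibitem[OP]{OP} N. Ozawa, S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).
\bibitem[Pop]{Pop} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).
\bibitem[Sch]{Sch} S. Schmidt, \emph{On the quantum symmetry of distance-transitive graphs}, arXiv:1906.06537.
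\bibitem[Ser]{Ser} H. Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).
\bibitem[Sl1]{Sl1} W. Slofstra, \emph{Tsirelson's problem and an embedding theorem for groups arising from non-local games}, J. Amer. Math. Soc. 33 (2020).
\bibitem[Sl2]{Sl2} W. Slofstra, \emph{The set of quantum correlations is not closed}, Forum Math. Pi 7 (2019).
\bibitem[SW]{SW} R. Speicher, M. Weber, \emph{Quantum groups with partial commutation relations}, arXiv:1603.09192.
\bibitem[SpW]{SpW} R. Speicher, J. Wysocza\'nski, \emph{Mixtures of classical and free independence}, arXiv:1603.08758.
\bibitem[Vae]{Vae} S. Vaes, \emph{Normalizers inside amalgamated free product von Neumann algebras}, Publ. Res. Inst. Math. Sci. 50 (2014).

\end{thebibliography}

\end{document}
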